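\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ddb}{\partial\bar\partial}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\PsiLau}{\Psi_{\rm Lau}}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}

\title{Microscopic rigidity of the Laughlin phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study particles in the lowest Landau level with the Haldane pseudopotential whose densest zero mode is Laughlin's function of exponent $\ell$. For every $\ell\geq 2$ we prove that a state of small interaction energy which nearly saturates the incompressibility bound has Laughlin's form on the scale of the magnetic length: given the particles outside a typical microscopic disc, the wave function inside is close in norm to Laughlin's. The error is a power of the energy density and of the density deficit, uniformly in the size of the system. It follows that this local form is stable under arbitrary weak perturbations, and that the translation invariant ground states at filling $1/\ell$ are in one-to-one correspondence with the stationary Gibbs states of the classical one-component plasma at inverse temperature $2\ell$. No spectral gap is assumed.
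\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

Laughlin's theory of the fractional quantum Hall effect~\cite{Lau} rests on the wave function
\begin{equation}\label{eq:Lau}
\PsiLau(Z)=c\,\Delta(Z)^\ell e^{-|Z|^2/2},\qquad \Delta(Z)=\prod_{i<j}(z_i-z_j),\qquad Z\in\C^N .
\end{equation}
It describes a droplet of fermions ($\ell$ odd) or bosons ($\ell$ even) with filling factor $1/\ell$. It is a ground state of the pseudopotential Hamiltonian~\cite{Hal,TK}
\begin{equation}\label{eq:H}
H_N=\sum_{i<j}\ \sum_{m<\ell}\pi^{(m)}_{ij}
\end{equation}
on the lowest Landau level, where $\pi^{(m)}_{ij}$ projects the pair $(i,j)$ on relative angular momentum~$m$. However, the kernel of $H_N$ contains all square integrable products $F\PsiLau$ with $F$ holomorphic and symmetric, and $F$ may carry further correlations. One has to explain why a large sample, with a trap, impurities and a small density of excitations, should be described by~\eqref{eq:Lau} and not by one of these competitors.

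Rougerie and Yngvason~\cite{RY1,RY2} approached this question through incompressibility. In~\cite{RY2} they bounded the filling factor of every zero mode by $4/\ell$, in a weak sense. They conjectured that the right bound is $1/\ell$, and that an external potential never favors correlations beyond Laughlin's. The sharp bound was proved by Lieb, Rougerie and Yngvason~\cite{LRY} and brought down to microscopic scales by Thoma~\cite{Tho}. It is shown in~\cite{RY3,OR} that uncorrelated quasi-holes asymptotically attain the least energy in macroscopic potentials. These theorems concern densities and energies. They leave open whether a state which attains the bound $1/\ell$ has anything else in common with~\eqref{eq:Lau}.

A second approach is through the spectral gap of $H_N$. A uniform gap has recently been proved for $\ell=3$ in~\cite{OA1,SK}; see~\cite{ST} for an account of the cases $\ell=2,3$. For $\ell=3$, on the sphere and without quasi-holes, it survives weak scalar potentials~\cite{OA2}. We know of no uniform gap in two dimensions for $\ell\geq4$. For large $\ell$ none should be expected: $|\PsiLau|^2$ is the Gibbs measure of the one-component plasma at inverse temperature $2\ell$, and simulations show that this plasma freezes near $2\ell=140$~\cite{CLWH}.

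In this paper we treat the case of equality in the incompressibility bound, quantitatively and for all $\ell$. We show that maximal density and small interaction energy force the wave function itself to be locally of Laughlin's form.

\subsection{Main results}

Fix $\ell\geq2$. We write $dz$ for Lebesgue measure \emph{divided by $\pi$}, and $|A|$ for the corresponding measure of a set. Thus the disc $D(x,t)$ has measure $t^2$, and $\ddb|z|^2=1$, $\ddb\log|z|^2=\delta_0$.

Let $\Omega$ be a disc or the plane. Let $\B_N(\Omega)$ be the space of holomorphic functions in $L^2(\Omega^N,e^{-|Z|^2}dZ)$ that are symmetric ($\ell$ even) or antisymmetric ($\ell$ odd). A \emph{state in $\Omega$} is a density matrix $\Gamma=\sum_\alpha\nu_\alpha\proj{\Phi_\alpha}$ with unit vectors $\Phi_\alpha\in\B_{N_\alpha}(\Omega)$. The symbols $\PP$ and $\EE$ refer to drawing first $\Phi=\Phi_\alpha$ with probability $\nu_\alpha$, and then the configuration $X=\{z_1,\dots,z_N\}$ with law $|\Phi|^2e^{-|Z|^2}dZ$. The local filling factor $\rho$ is defined by $\EE\,\#(X\cap A)=\int_A\rho$.

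To measure the failure of a holomorphic function $g$ to vanish to order $\ell$ at $z$, put
\[
J_zg=\sum_{m<\ell}\frac1{m!}\,\big|(\partial-\bar z)^mg(z)\big|^2e^{-|z|^2}.
\]
The interaction energy density of $\Phi\in\B_N(\Omega)$ is
\begin{equation}\label{eq:e}
e(z)=N(N-1)\int_{\Omega^{N-2}}J_z\big[\Phi(\,\cdot\,,z,Z')\big]\,e^{-|z|^2-|Z'|^2}dZ',
\end{equation}
and it is extended linearly to mixed states. For $\Omega=\C$ one has (see Section~\ref{sec:stab})
\begin{equation}\label{eq:basic}
2^{-\ell}\langle H_N\rangle\leq\int_\C e\leq2\langle H_N\rangle,\qquad \rho(z)\leq1+\tfrac12e(z).
\end{equation}

Let $D=D(x,a)\subset\Omega$, let $M=\#(X\cap D)$ and $Y=X\setminus D$. The \emph{conditional wave function} $\varphi_D$ is $\Phi(\,\cdot\,,Y)$, normalized in $\B_M(D)$. The \emph{restriction} of $\Gamma$ to $D$ is the state $\Gamma_D=\EE\proj{\varphi_D}$. It has the same $\rho$ and $e$ in $D$ as $\Gamma$.

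Fix a smooth radial function $0\leq\chi\leq1$, equal to $1$ on $D(0,\frac12)$ and supported in $D(0,1)$. For $r\geq4a$ we compare $\varphi_D$ with the \emph{local Laughlin function}
\begin{equation}\label{eq:psi}
\psi^r_x(\zeta)=c\,\Delta(\zeta)^\ell\prod_{j=1}^Mf_x(\zeta_j),\qquad
f_x(z)=e^{\bar xz}\prod_{y\in Y}\Big(1-\frac{z-x}{y-x}\Big)^{\ell\chi((y-x)/r)},
\end{equation}
normalized in $\B_M(D)$, with principal powers. This is what one gets from~\eqref{eq:Lau} by freezing the particles outside $D$ and replacing the distant ones by a uniform background, which contributes the factor $e^{\bar xz}$. It depends on the configuration in $D(x,r)$, but not on the state. The distance between the two functions is measured by
\begin{equation}\label{eq:q}
q^r_{a,M}(x)=\EE\Big[\one_{\#(X\cap D(x,a))=M}\,\big(1-|\langle\psi^r_x,\varphi_{D(x,a)}\rangle|^2\big)\Big].
\end{equation}

\begin{theorem}[\textbf{Saturation forces Laughlin's wave function}]\label{thm:main}\mbox{}\\
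There is $\theta=\theta(\ell)>0$, and for all $a\geq1$ and $M\geq1$ there are constants $C,p$, such that the following holds. Let $S^{-1}\leq\eps\leq1$ and consider a state in $D(0,2S)$ with
\begin{equation}\label{eq:hyp}
\int_{D(0,S)}\rho\geq(1-\eps)\frac{S^2}\ell,\qquad
\int_{D(0,2S)}e\leq\eps S^2,\qquad
\int_{D(0,2S)}\rho\leq5S^2 .
\end{equation}
Then, for $4a\leq r\leq S$,
\begin{equation}\label{eq:main}
\frac1{S^2}\int_{D(0,S)}q^r_{a,M}(x)\,dx\leq C\big(r^{-1}+r^p\eps\big)^\theta .
\end{equation}
\end{theorem}

The choice $r=\eps^{-1/(p+1)}$ gives a power of $\eps$. For the restriction of a state in the plane, the last condition in~\eqref{eq:hyp} follows from the second by~\eqref{eq:basic}. Nothing is assumed outside $D(0,2S)$, and inside it the number of quasi-holes and the energy may both be proportional to the area. This is what is needed for extensive perturbations.

\begin{corollary}[\textbf{Stability without a gap}]\label{cor:stab}\mbox{}\\
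Let $0<\kappa\leq1$, $0\leq\lambda\leq\kappa$, and let $W$ be any self-adjoint operator on $\B_N(\C)$ with $\|W\|\leq N$. Let $\Phi$ be a ground state of
\[
H_N+\frac\kappa N\sum_{j=1}^N|z_j|^2+\lambda W,
\]
or any unit vector whose energy does not exceed that of Laughlin's function. If $\delta=\kappa+\lambda/\kappa+N^{-1/2}$ is small enough, then~\eqref{eq:hyp} holds with $S=\sqrt{\ell N}$ and $\eps=\delta^c$. The exponent $c>0$ and the threshold for $\delta$ depend only on $\ell$.
\end{corollary}

We turn to infinite systems. An \emph{infinite-volume state} is a family $\omega=(\Gamma_D)$ of states, one for each disc, compatible under restriction. The particle positions then form a point process $\mu_\omega$. The magnetic translation
\[
(T_x\Phi)(Z)=\Phi(z_1+x,\dots,z_N+x)\prod_je^{-\bar xz_j-|x|^2/2}
\]
maps $\B_N(D)$ unitarily onto $\B_N(D-x)$, and all the objects above are covariant under it. We call $\omega$ translation invariant if $T_x\Gamma_DT_x^*=\Gamma_{D-x}$, and a \emph{ground state} if $e\equiv0$.

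A \emph{stationary Gibbs state of the plasma} is a stationary point process of intensity $dz/\ell$ that satisfies the canonical Dobrushin--Lanford--Ruelle (DLR) equations in the following form. For each $a\geq1$, the law of the points in $D(x,a)$, given their number and the points outside, is the limit of $|\psi^r_x|^2e^{-|\zeta|^2}d\zeta$ as $r\to\infty$, in total variation and in probability. The parameter $r$ only prescribes how the field of the distant charges is summed.

\begin{theorem}[\textbf{Classification of the ground states at filling $1/\ell$}]\label{thm:class}\mbox{}\\
A translation invariant ground state with finite filling factor has $\rho\leq1/\ell$. The map $\omega\mapsto\mu_\omega$ is an affine bijection from the translation invariant ground states with $\rho=1/\ell$ onto the stationary Gibbs states of the plasma. Its inverse is given by the trace norm limit
\begin{equation}\label{eq:inverse}
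\Gamma_{D(x,a)}=\lim_{r\to\infty}\EE_\mu\proj{\psi^r_x},\qquad a\geq1 .
\end{equation}
\end{theorem}

\begin{corollary}[\textbf{Universality of the bulk}]\label{cor:bulk}\mbox{}\\
Let $\Gamma_N$ be states in the plane that satisfy~\eqref{eq:hyp} with $S_N\to\infty$ and $\eps_N\to0$, and let
\[
\overline\Gamma_N=\frac1{S_N^2}\int_{D(0,S_N)}T_x\Gamma_NT_x^*\,dx .
\]
Every subsequence has a further subsequence along which the restrictions of $\overline\Gamma_N$ to all discs converge in trace norm, and the limit is~\eqref{eq:inverse} for a stationary Gibbs state $\mu$. If the plasma has only one such state, all these sequences have the same limit as Laughlin's function with $S_N=\sqrt{\ell N}$.
\end{corollary}

In the trap problem of~\cite{RY2}, the rescaled densities of approximate minimizers converge to a bathtub profile, for the potentials treated in~\cite{RY3}. Theorem~\ref{thm:main} and Corollary~\ref{cor:bulk} therefore apply in every macroscopic disc of the filled region. This gives a microscopic form of the second conjecture of~\cite{RY2}: in that region \emph{every} approximate minimizer is locally free of additional correlations.

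We do not prove a spectral gap, nor that the plasma has a unique stationary Gibbs state. By Theorem~\ref{thm:class}, the latter property is equivalent to uniqueness of the quantum ground state, and it will fail at large $\ell$ if the plasma breaks rotation symmetry. On the classical side, DLR equations for limits of the finite plasma are due to Lebl\'e~\cite{Leb}, and uniqueness in a class of regular processes is known at high temperature~\cite{BL}.

\subsection{Method of proof: Counting degrees}

The earlier density bounds use only that $\log|F|$ is subharmonic in each variable. Here symmetry and joint analyticity are essential. The proof has three steps.
\begin{itemize}
\item As a function of one particle, $\Phi$ nearly vanishes to order $\ell$ at the others. At saturation these zeros use up the magnetic flux, and the Coulomb potential of a typical configuration on a disc of radius $R$ is harmonic up to $O(\log R)$.
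\item A Liouville argument then shows that $\Phi$, divided by a Laughlin factor, is locally close to a polynomial whose degree in each variable is at most some $d=d(\ell)$. This alone would still allow every particle to see $d$ additional zeros next to it.
\item A \emph{symmetric} polynomial of degree $d$ in each variable has \emph{total} degree $d$ in the elementary symmetric functions. Consequently $\Phi$ cannot deviate from Laughlin's form in $d+1$ distant discs at once. The deviations are detected by commuting projections, so they are rare.
\end{itemize}

Several ideas are borrowed. The screening regions in the first step are those of~\cite{LRY}, and the maximum principle applied in them descends from the argument of Lieb used in~\cite{RY2}. The identity for resampling one particle was used for the pure plasma by Ameur~\cite{Ame}. Division by a function of Weierstrass type is standard in the theory of Bargmann spaces~\cite{Sei}. The last step is modeled on the bound of the total influence of a function by its degree~\cite{OD}.

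Section~\ref{sec:config} contains the first step. The other two, and the proof of Theorem~\ref{thm:main}, are in Section~\ref{sec:wave}. The remaining results are derived in Section~\ref{sec:appl}.

\section{Estimates for typical configurations}\label{sec:config}

In this section all constants depend only on $\ell$ (and the fixed function $\chi$). We write $|G(\zeta)|_*=|G(\zeta)|e^{-|\zeta|^2/2}$, in any number of variables. A holomorphic function satisfies the mean value inequality
\begin{equation}\label{eq:mv}
|g(z)|_*^2\leq2\int_{D(z,1)}|g|_*^2 .
\end{equation}
Its \emph{jet} at $z$ is the entire function
\[
g_{[z]}(\zeta)=e^{\bar z(\zeta-z)}\sum_{m<\ell}\frac{(\zeta-z)^m}{m!}(\partial-\bar z)^mg(z).
\]
The difference $g-g_{[z]}$ vanishes to order $\ell$ at $z$, and by the Cauchy--Schwarz inequality
\begin{equation}\label{eq:jet}
|g_{[z]}(\zeta)|_*^2\leq J_zg\qquad\text{for all }\zeta .
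\end{equation}

\subsection{Screening of the Coulomb potential}

We use the following known fact (partial balayage~\cite{GS}, or the Thomas--Fermi theory of~\cite{LRY}). For each finite $X\subset\C$ there is a compactly supported function $w_X\geq0$, continuous off $X$ and infinite on $X$, such that
\begin{equation}\label{eq:bal}
\ddb w_X=\one_{\Sigma_X}-\ell\sum_{x\in X}\delta_x,\qquad \Sigma_X=\{w_X>0\}.
\end{equation}
In particular $|\Sigma_X|=\ell\,\#X$. To account for the singularities we put
\[
\Lambda_X(z)=\ell\log\min\{1,\dist(z,X)^2\}.
\]

\begin{proposition}[\textbf{Separation and screening}]\label{pro:det}\mbox{}\\
There are constants $A,K_0,L_0$ with the following property. Let $L\geq L_0$ and let $X\subset D(0,L)$ be finite. Suppose that for each $x\in X$ there is a holomorphic function $g$ on $D(0,4L)$ with
\begin{equation}\label{eq:regular}
|g(x)|_*=1,\qquad\int_{D(0,4L)}|g|_*^2\leq L^6,\qquad\sum_{x'\in X\setminus\{x\}}J_{x'}g\leq L^{-A}.
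\end{equation}
Then the points of $X$ are at least $8L^{-4}$ apart, and
\begin{equation}\label{eq:det}
\Sigma_X\subset D(0,L+\log L),\qquad|w_X+\Lambda_X|\leq K_0\log L .
\end{equation}
\end{proposition}

We first draw the consequence for quantum states. Call a configuration $X$ \emph{screened in $D(x,R)$} if its points in $D(x,R+1)$ are at least $R^{-16}$ apart and there is a function $u$ on $D(x,R)$ with
\begin{equation}\label{eq:screened}
\ddb u=\ell\sum_{z\in X}\delta_z-1,\qquad|u-\Lambda_X|\leq(4K_0+4)\log R .
\end{equation}
By the separation, the mean of $|\Lambda_X|$, hence of $|u|$, over any unit disc in $D(x,R)$ is then at most $C\log R$. Testing~\eqref{eq:screened} with a cutoff function shows that $D(x,3R/4)$ contains at most $CR^2$ points.

\begin{corollary}[\textbf{Saturated states are screened}]\label{cor:screen}\mbox{}\\
Assume~\eqref{eq:hyp}, with $S^{-1}\leq\eps\leq1$. If $L_0\leq R^4\leq S/5$, then
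\begin{equation}\label{eq:screenprob}
\frac1{S^2}\int_{D(0,S)}\PP\big(X\text{ is not screened in }D(x,R)\big)\,dx\leq C\big(R^{-1}+R^{4A+16}\eps\big).
\end{equation}
\end{corollary}

\begin{proof}
Let $L_0\leq L\leq S/5$, $|y|\leq S+L$ and $B=D(y,L)$. To a particle $z_j\in B$ we attach the function
\[
g_j(\zeta)=\frac{\Phi(z_1,\dots,z_{j-1},\zeta,z_{j+1},\dots,z_N)}{\Phi(Z)}\,e^{|z_j|^2/2},
\]
for which $|g_j(z_j)|_*=1$. In the next two expectations the denominator cancels the probability density, and the integral over $z_j$ gives $|B|=L^2$:
\[
\EE\sum_{z_j\in B}\int_{D(y,4L)}|g_j|_*^2=L^2\int_{D(y,4L)}\rho,\qquad
\EE\sum_{z_j\in B}\ \sum_{z_i\in B,\,i\neq j}J_{z_i}g_j=L^2\int_Be .
\]
Call $z_j$ regular if its terms in these two sums are at most $L^6$ and $L^{-A}$ respectively. The expected number $\iota(y)$ of irregular particles in $B$ satisfies
\begin{equation}\label{eq:iota}
\iota(y)\leq L^{-4}\int_{D(y,4L)}\rho+L^{A+2}\int_Be .
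\end{equation}
After a magnetic translation, Proposition~\ref{pro:det} applies to the set of regular particles. Let $w$ and $\Sigma$ be associated with this set by~\eqref{eq:bal}. Since $|\Sigma\setminus B|\leq CL\log L$,
\begin{equation}\label{eq:void}
0\leq v(y):=\EE|B\setminus\Sigma|\leq L^2-\ell\int_B\rho+\ell\,\iota(y)+CL\log L .
\end{equation}
The last two conditions in~\eqref{eq:hyp} give $\int_{D(0,S+L)}\iota\leq(80L^{-2}+L^{A+4}\eps)S^2$. For $t\leq S$ we integrate~\eqref{eq:void} over $y\in D(0,t+L)$ and use $(t+L)^2\leq t^2+3L\eps S^2$. The result is
\begin{equation}\label{eq:incomp}
\ell\int_{D(0,t)}\rho+\frac1{L^2}\int_{D(0,t+L)}v\leq t^2+CS^2\Big(\frac{\log L}L+L^{A+2}\eps\Big).
\end{equation}
So far the first condition in~\eqref{eq:hyp} has not been used. Combined with~\eqref{eq:incomp} for $t=S$, it gives
\begin{equation}\label{eq:voidmean}
\frac1{L^2}\int_{D(0,S+L)}v\leq CS^2\Big(\frac{\log L}L+L^{A+2}\eps\Big).
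\end{equation}

Now take $L=R^4$. Suppose that all particles in $B$ are regular, that $D(x,R+1)\subset B$, and that $|D(x,R)\setminus\Sigma|\leq1$. Then $X$ is screened in $D(x,R)$, with
\[
u(z)=-w(z)-\int_{D(x,R)\setminus\Sigma}\log|z-\xi|^2d\xi .
\]
Markov's inequality therefore yields
\[
\int_B\PP\big(X\text{ is not screened in }D(x,R)\big)\,dx\leq CRL+L^2\iota(y)+R^2v(y).
\]
Integrating over $y\in D(0,S+L)$, dividing by $L^2S^2$ and using~\eqref{eq:voidmean}, we obtain~\eqref{eq:screenprob}.
\end{proof}

\subsection{Proof of Proposition~\ref{pro:det}}

We shall choose $K_0$, then $A\geq1$, and $L_0$ last. Put $\eta=L^{-4}$. By~\eqref{eq:mv}, the function $g$ attached to $x\in X$ satisfies $|g|_*^2\leq2L^6$ on $D(0,3L)$. Let $x'$ be another point of $X$ with $|x-x'|\leq1$. The holomorphic function $T_{x'}g$ has derivative at most $CL^3$ on the unit disc. Its modulus is at most $L^{-1/2}$ at $0$ and at least $1$ at $x-x'$. Hence $|x-x'|\geq8\eta$.

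We prove~\eqref{eq:det} by induction on $\#X$. It is trivial for $X=\emptyset$, and the hypothesis passes to subsets. Let $X=X'\cup\{x_0\}$, where~\eqref{eq:det} holds for $X'$, and write $w=w_X$, $\Sigma=\Sigma_X$.

\subsubsection*{A rough bound}
Let $w_0$ be the compactly supported function, radial about $x_0$, with $\ddb w_0=\one_{E}-\ell\delta_{x_0}$, where $E=\{9L^2<|z-x_0|^2<9L^2+\ell\}$. By Newton's theorem
\[
0\leq w_0\leq\ell\log^+\big(16L^2/|z-x_0|^2\big).
\]
The annulus $E$ does not meet $\Sigma_{X'}$. Hence $w-w_{X'}-w_0$ is subharmonic in $\Sigma$, and it is nonpositive on $\partial\Sigma$. It follows that $w\leq w_{X'}+w_0$, so that
\begin{equation}\label{eq:rough}
w(z)\leq K_1\log L\qquad\text{if }\dist(z,X)\geq\eta,
\end{equation}
with $K_1$ depending only on $K_0$ and $\ell$.

Let $t=\sqrt{K_1\log L}$, and suppose that $z_0\in\Sigma$ with $|z_0|\geq L+1+t$. The function $w-|\cdot-z_0|^2$ is harmonic in $\Sigma\cap D(z_0,t)$, nonpositive on the boundary of this set, and positive at $z_0$. This is impossible, and the first claim in~\eqref{eq:det} follows.

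\subsubsection*{From approximate to exact zeros}
H\"ormander's theorem~\cite[Theorem~4.4.2]{Hor} states that if $\phi$ is subharmonic on $\C$ and $\int|f|^2e^{-\phi}<\infty$, then $\bar\partial v=f$ has a solution with
\[
\int|v|^2e^{-\phi}(1+|z|^2)^{-2}\leq\int|f|^2e^{-\phi}.
\]
Fix $x\in X$ and its function $g$. We apply the theorem with $\phi=|z|^2-w$, which is subharmonic by~\eqref{eq:bal}, and with
\[
f=\bar\partial b,\qquad b(z)=\sum_{x'\in X\setminus\{x\}}\chi\Big(\frac{z-x'}{2\eta}\Big)\,g_{[x']}(z).
\]
The terms of $b$ have disjoint supports in $D(0,2L)$, and~\eqref{eq:rough} holds on the support of $f$. By~\eqref{eq:jet}, $|b|_*^2\leq L^{-A}$ and $\int|f|^2e^{-\phi}\leq CL^{10+K_1-A}$. Since $w\geq0$, the entire function $b-v$ satisfies
\[
\int_{D(0,4L)}|b-v|_*^2\leq CL^{14+K_1-A}.
\]
Near $x'\in X$ the function $v$ is holomorphic and $e^{-\phi}$ is comparable to $|z-x'|^{-2\ell}$, so $v$ vanishes to order $\ell$ at $x'$. Choose $A=K_1+15$ and put $h=g-b+v$. Then $h$ vanishes to order $\ell$ on $X\setminus\{x\}$. By~\eqref{eq:mv}, $|h(x)|_*\geq\frac12$, and $|h|_*\leq2L^3$ on $D(0,2L)$.

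\subsubsection*{The improved bound}
The function $\log|h|_*^2+w+\ell\log|\cdot-x|^2$ is subharmonic in $\Sigma$, and $w=0$ on $\partial\Sigma$. The maximum principle gives
\begin{equation}\label{eq:regpart}
\lim_{z\to x}\big(w(z)+\ell\log|z-x|^2\big)\leq\log(16L^6)+\ell\log(9L^2)\leq(2\ell+7)\log L .
\end{equation}
This bound no longer involves $K_0$, nor do the constants below.

The function $w+\ell\log|\cdot-x|^2-|\cdot-x|^2$ is superharmonic. By~\eqref{eq:regpart}, the mean of $w$ over the annulus $\eta/2<|z-x|<2\eta$ is at most $C\log L$. As $w$ is nonnegative and subharmonic off $X$, we get $w\leq C\log L$ on the circle $|z-x|=\eta$. This holds for every $x\in X$, so $0\leq w\leq C\log L$ outside the discs $D(x,\eta)$. Inside such a disc, $w+\ell\log|\cdot-x|^2$ has $\ddb$ between $0$ and $1$ and boundary values $O(\log L)$. Altogether $|w+\Lambda_X|\leq C\log L$, and we take this constant as $K_0$. \qed

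\section{Estimates for conditional wave functions}\label{sec:wave}

Fix $a$ and $M$. We define an orthogonal projection $Q_x$ on the (anti)symmetric functions in $L^2(\Omega^N,e^{-|Z|^2}dZ)$. On configurations with exactly $M$ particles in $D(x,a)$, it acts on these particles, the others being fixed, as $1-\proj{\psi^r_x}$. On all other configurations it is zero. Then
\[
q^r_{a,M}(x)=\Tr\Gamma Q_x ,
\]
and this number depends only on $\Gamma_{D(x,r)}$. If $|x-x'|\geq2r$, the projections $Q_x$ and $Q_{x'}$ commute: once the particles outside the two small discs and the numbers inside are fixed, they act on different tensor factors.

\begin{proposition}[\textbf{No simultaneous deviations}]\label{pro:joint}\mbox{}\\
There is an integer $k=k(\ell)$, and for all $a,M$ there are $p_1,p_2,r_0$, such that the following holds. Let $r\geq r_0$, $R=r^{p_1}$, and let $\Gamma$ be a state in $\Omega\supset D(x,5R)$. If $|x_c-x|\leq r^2$ for $c=1,\dots,k$ and the $x_c$ are at least $2r$ apart, then $\Tr\Gamma Q_{x_1}\cdots Q_{x_k}\leq\beta(x)$, where
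\begin{align*}
\beta(x)=\frac2r+r^{p_2}\int_{D(x,3R)}e&+\PP\big(X\text{ is not screened in }D(x,r^4)\big)\\
&+\PP\big(X\text{ is not screened in }D(x,4R)\big).
\end{align*}
\end{proposition}

The proof occupies the next two subsections. We may take $x=0$. For the moment $k\geq2$ is arbitrary, and $n=kM$. \emph{Constants $K$ depend only on $\ell$. Constants $C$ may also depend on $a,M,k$, but not on $p_1$.} We shall choose $k$ in terms of $K$, then $p_1\geq8n$ in terms of $C$, and finally $r_0$.

\subsection{Approximation by polynomials of bounded degree}

Call the discs $D(x_c,a)$ cells, and let $\cC=\prod_cD(x_c,a)^M\subset\C^n$. For $U\subset\C^n$ write $\|G\|_U^2=\int_U|G|_*^2$. On the event $\mathcal E$ that each cell contains $M$ particles, let $\zeta^0\in\cC$ be their positions and $Y$ the remaining particles. Let $\varphi$ be the function $\Phi(\,\cdot\,,Y)$ on $\Omega^n$, normalized so that $\|\varphi\|_\cC=1$. Then
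\begin{equation}\label{eq:prodQ}
\Tr\Gamma Q_{x_1}\cdots Q_{x_k}=\EE\Big[\one_{\mathcal E}\,\Big\|\bigotimes_{c=1}^k\big(1-\proj{\psi^r_{x_c}}\big)\varphi\Big\|_\cC^2\Big].
\end{equation}

\subsubsection*{Removing exceptional configurations}
Let $\mathcal S$ be the event that $X$ is screened in $D(0,r^4)$ and in $D(0,4R)$. On $\mathcal S$,
\begin{equation}\label{eq:sparse}
\#(Y\cap D(0,3R))\leq KR^2,\qquad\#(Y\cap D(0,4r^3))\leq Kr^8 .
\end{equation}
Put $U=D(0,3R)\times D(0,4r^3)^{n-1}$ and, with $\zeta'=(\zeta_2,\dots,\zeta_n)$,
\[
\cJ=\int_{D(0,3R)^{n-1}}\Big(J_{\zeta_2}[\varphi(\,\cdot\,,\zeta')]+\sum_{y\in Y\cap D(0,3R)}J_y[\varphi(\,\cdot\,,\zeta')]\Big)e^{-|\zeta'|^2}d\zeta' .
\]
Given $\Phi$, the law of $Y$ on $\mathcal E$ is
\[
\frac{N!}{(M!)^k(N-n)!}\,\|\Phi(\,\cdot\,,Y)\|_\cC^2\,e^{-|Y|^2}dY,
\]
restricted to $Y$ outside the cells. It cancels the normalization of $\varphi$. Hence $\EE[\one_{\mathcal E\cap\mathcal S}\|\varphi\|_U^2]$ is at most the expected number of ordered $n$-tuples of particles that lie in $U$ and whose complement satisfies~\eqref{eq:sparse}. There are never more than $(KR^2+n)(Kr^8+n)^{n-1}\leq R^3$ such tuples.

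The same cancellation bounds $\EE[\one_{\mathcal E\cap\mathcal S}\,\cJ]$ by the integral of~\eqref{eq:e} over $z\in D(0,3R)$, with a counting factor inserted. This factor counts ordered $(n-2)$-tuples and $(n-1)$-tuples of coordinates of $Z'$ in $D(0,3R)$, and it vanishes if there are more than $KR^2+n$ such coordinates. Thus $\EE[\one_{\mathcal E\cap\mathcal S}\,\cJ]\leq R^{2n}\int_{D(0,3R)}e$.

Let $A'$ be a constant to be fixed below. By Markov's inequality, the bounds
\begin{equation}\label{eq:good}
\|\varphi\|_U^2\leq R^4,\qquad\cJ\leq R^{-A'}
\end{equation}
hold on $\mathcal E\cap\mathcal S$, except with probability $R^{-1}+R^{2n+A'}\int_{D(0,3R)}e$. We take $p_2=p_1(2n+A')$. It remains to prove a deterministic statement: \emph{on $\mathcal E\cap\mathcal S$, the bounds~\eqref{eq:good} imply that the squared norm in~\eqref{eq:prodQ} is at most $1/r$.}

\subsubsection*{A reference function}
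Let $u$ and $u'$ be the potentials~\eqref{eq:screened} in $D(0,4R)$ and $D(0,r^4)$. Their difference is harmonic in $D(0,r^4)$ and bounded by $K\log R$, so it oscillates by at most $1$ on $D(0,5r^3)$. After subtracting from $u$ a constant of size at most $K\log R$, we have $|u-u'|\leq1$ on that disc. Put
\[
u_Y(z)=u(z)-\ell\sum_{j=1}^n\log|z-\zeta^0_j|^2,\qquad\text{so that}\qquad\ddb u_Y=\ell\sum_{y\in Y}\delta_y-1 .
\]
The screening bounds give
\begin{align}
&\int_{D(z,1)}|u_Y|\leq C\log r&&\text{for }|z|\leq4r^3,\label{eq:u1}\\
&\int_{D(z,1)}u_Y\geq-(2\ell n+K)\log R&&\text{for }|z|=R,\label{eq:u2}\\
&\Lambda_Y(z)-C\log R\leq u_Y(z)\leq C\log R&&\text{for }|z|\leq3R.\label{eq:u3}
\end{align}
In~\eqref{eq:u3} we used $\Lambda_X\geq\Lambda_Y+\sum_j\Lambda_{\{\zeta^0_j\}}$ for the lower bound, and the subharmonicity of $u_Y+|z|^2$ for the upper bound. There is a holomorphic function $\sigma$ on $D(0,4R)$ with $\log|\sigma|_*^2=u_Y$. Its zeros are the points of $Y$, each of order $\ell$. Our reference function is
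\[
\Theta(\zeta)=\Delta(\zeta)^\ell\prod_{j=1}^n\sigma(\zeta_j).
\]

\subsubsection*{Division}
We claim that there is a symmetric holomorphic function $F$ on $D(0,2R)^n$ with
\begin{equation}\label{eq:division}
|\varphi-F\Theta|_*\leq R^{-1}\qquad\text{on }D(0,3R/2)^n .
\end{equation}
For a zero mode one simply takes $F=\varphi/\Theta$.

In general, let $\eta=(4R)^{-17}$, and call $\zeta$ \emph{generic} if its coordinates are at distance at least $2\eta$ from each other and from $Y$. By~\eqref{eq:u3}, $|\Theta|_*\leq R^C$ on $D(0,3R)^n$, and $|\Theta|_*\geq R^{-C}$ there whenever these distances are at least $\eta$. By~\eqref{eq:sparse} we can choose radii $2R<R_1<\dots<R_n<2R+1$ such that every point of the torus $\{|t_j|=R_j\}$ is generic. Define $F_0$ on $D(0,2R)^n$ by the contour integral
\[
F_0(\zeta)=\frac1{(2\pi i)^n}\oint_{|t_1|=R_1}\!\!\cdots\oint_{|t_n|=R_n}\frac{\varphi(t)}{\Theta(t)}\prod_{j=1}^n\frac{dt_j}{t_j-\zeta_j}.
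\]
For generic $\zeta\in D(0,2R-1)^n$ we evaluate the integrals by residues, in the order $j=1,\dots,n$. The poles $t_j=\zeta_j$ produce $\varphi(\zeta)/\Theta(\zeta)$. At step $j$ there are at most $CR^2$ other poles, of order at most $\ell$, located at points of $Y$ and at $\zeta_1,\dots,\zeta_{j-1}$. The residue at such a pole is an integral over a circle of radius $\eta$, in which $\varphi$ may be replaced by its jet in the variable $t_j$.

These jets satisfy $|\cdot|_*^2\leq R^C\cJ$. For a pole at $y\in Y$ this follows from~\eqref{eq:jet}, the (anti)symmetry of $\varphi$, and~\eqref{eq:mv} in the other variables. For a collision of two coordinates, apply~\eqref{eq:mv} to the holomorphic functions $\zeta'\mapsto(\partial_1^m\varphi)(\zeta_2,\zeta')$, $m<\ell$; passing between the operators $\partial^m$ and $(\partial-\bar\zeta_2)^m$ costs only a power of $R$.

Hence $|F_0-\varphi/\Theta|\leq R^C\cJ^{1/2}$ at generic points. As $\varphi/\Theta$ is symmetric, the symmetrization $F$ of $F_0$ obeys the same bound, and $|\varphi-F\Theta|_*\leq R^C\cJ^{1/2}$ at generic points. We remove the genericity condition from one coordinate after another. To do so, we apply the maximum principle, after a magnetic translation, on a circle of radius at most $1$ about that coordinate which stays $2\eta$ away from $Y$ and from the other coordinates. Such a circle exists by~\eqref{eq:sparse}. This proves~\eqref{eq:division} if $A'$ is large enough.

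\subsubsection*{The degree}
Let $|\zeta_1|=R$ and $|\zeta_j|\leq2r^3$ for $j\geq2$. By~\eqref{eq:good}, \eqref{eq:mv} and~\eqref{eq:division}, we have $|F\Theta|_*\leq R^3$ on the unit polydisc centered at $\zeta$. Consider the mean of $\log|\Theta|_*^2$ over this polydisc. The $n-1$ factors of $\Delta^\ell$ that contain $\zeta_1$ contribute at least $2\ell(n-1)\log R-C$. This compensates the term proportional to $n$ in~\eqref{eq:u2}. By~\eqref{eq:u1}, all other factors contribute at least $-C\log r$. The mean is thus at least $-K\log R-C\log r$. Since $\log|F|$ is plurisubharmonic,
\[
\log|F(\zeta)|^2\leq K\log R+C\log r\leq(K+1)\log R
\]
if $p_1\geq C$. So there is an integer $d$, \emph{depending only on $\ell$}, such that $|F(\zeta)|\leq R^{d/2-1}$. We now fix
\[
k=d+1 .
\]

By Cauchy's estimates, the Taylor coefficients of $F$ at the origin satisfy
\[
|F_\alpha|\leq R^{d/2-1-\alpha_1}(2r^3)^{-\alpha_2-\dots-\alpha_n}.
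\]
On $D(0,r^3)^n$, the absolute values of the terms with $\alpha_1>d$ sum to at most $2^nR^{-3/2}$, because $r^3\leq R^{1/2}$. By symmetry the same holds for each variable. Let $P$ be the sum of the terms with all $\alpha_j\leq d$. It is a symmetric polynomial, and $|F-P|\leq1/R$ on $\cC$.

Let $\cC'=\prod_cD(x_c,2a)^M$. From~\eqref{eq:u1} and subharmonicity we get
\begin{equation}\label{eq:doubling}
r^{-C}\leq\sup_\cC|\Theta|_*\leq\sup_{\cC'}|\Theta|_*\leq r^C .
\end{equation}
If $p_1$ is large enough, it follows that
\begin{equation}\label{eq:poly}
\|\varphi-P\Theta\|_\cC\leq r^{-1}.
\end{equation}

\subsection{Symmetric polynomials on distant discs}

\subsubsection*{Total degree}
For $\zeta\in\cC$, let $I_c$ be the set of indices of the coordinates in cell $c$. Define numbers $\tau_{c,m}$ and $\tilde\tau_{c,m}$, $1\leq m\leq M$, by the partial fraction expansions
\[
\prod_{j\in I_c}\frac{t-\zeta_j}{t-x_c}=1+\sum_m\frac{\tau_{c,m}}{(t-x_c)^m},\qquad
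\prod_c\prod_{j\in I_c}\frac{t-\zeta_j}{t-x_c}=1+\sum_{c,m}\frac{\tilde\tau_{c,m}}{(t-x_c)^m}.
\]
Up to sign, the $\tau_{c,m}$ are the elementary symmetric functions of the $\zeta_j-x_c$, $j\in I_c$. On the circle $|t-x_c|=1$ the factors coming from other cells equal $1+O(1/r)$. Hence $|\tilde\tau-\tau|\leq C/r$ by Cauchy's formula.

The second expansion shows that the elementary symmetric functions of all $n$ coordinates are affine functions of $\tilde\tau$. The polynomial $P$ has total degree at most $d$ in these functions. Therefore $P=\Pi(\tilde\tau)$ for a polynomial $\Pi$ of total degree at most $d$. If $\|\Pi\|$ denotes the largest modulus of its coefficients, then
\begin{equation}\label{eq:tau}
|P-\Pi(\tau)|\leq Cr^{-1}\|\Pi\|\qquad\text{on }\cC .
\end{equation}

To use this we need the bound
\begin{equation}\label{eq:norms}
\|\Pi\|\,\sup_\cC|\Theta|_*\leq(\log r)^C\,\|\Pi(\tau)\Theta\|_\cC .
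\end{equation}
Move each cell to the origin by a magnetic translation of its coordinates. This turns $\Theta$ into a holomorphic function $\Theta_0$ whose modulus on $D(0,2a)^n$ is comparable to $|\Theta|_*$. Let $s(t)$ be the supremum of $|\Theta_0|$ on $D(0,t)^n$. Then $\log s$ is convex in $\log t$, and $s(2a)\leq r^Cs(a)$ by~\eqref{eq:doubling}. Hence $s(a+a/\log r)\leq Cs(a)$, and $|\nabla\Theta_0|\leq Cs(a)\log r$ on $D(0,a)^n$. So this polydisc contains a ball of radius $(C\log r)^{-1}$ on which $|\Theta_0|\geq s(a)/2$. In the translated coordinates, $\Pi(\tau)$ is a polynomial of degree at most $Md$. Its largest coefficient is comparable to $\|\Pi\|$, because the $\tau_{c,m}$ are algebraically independent. By scaling, its $L^2$ norm on the ball is at least $(\log r)^{-C}\|\Pi\|$. This proves~\eqref{eq:norms}.

Combining~\eqref{eq:poly}, \eqref{eq:tau} and~\eqref{eq:norms}, we find that $\|\Pi(\tau)\Theta\|_\cC\leq2$ and
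\begin{equation}\label{eq:approx}
\|\varphi-\Pi(\tau)\Theta\|_\cC\leq r^{-1}(\log r)^C .
\end{equation}

\subsubsection*{Identification of the reference function}
Let $z\in D(x_c,a)$ and $\chi_c=\chi((\cdot-x_c)/r)$. We pair $\ddb u_Y$ with the function $\xi\mapsto\chi_c(\xi)/(z-\xi)$. The $\ddb$ of this function is the sum of $-\partial\delta_z$ and a smooth function of size $O(r^{-3})$ supported in $D(x_c,r)$. By~\eqref{eq:u1} and Newton's theorem,
\[
\partial u_Y(z)+O\Big(\frac{\log r}r\Big)=\ell\sum_{y\in Y}\frac{\chi_c(y)}{z-y}-\int\frac{\chi_c(\xi)}{z-\xi}\,d\xi=\ell\sum_{y\in Y}\frac{\chi_c(y)}{z-y}-\overline{(z-x_c)} .
\]
Now $\partial u_Y=\sigma'/\sigma-\bar z$, and the other cells do not meet $D(x_c,r)$. The identity thus reads
\[
\frac{\sigma'}{\sigma}=\frac{f_{x_c}'}{f_{x_c}}+O\Big(\frac{\log r}r\Big)\qquad\text{on }D(x_c,a).
\]
The factors of $\Delta$ that join different cells are constant on $\cC$ up to a relative error $O(1/r)$. Consequently, for some constant $\gamma$,
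\[
\Theta=\gamma\,\Big(1+O\Big(\frac{\log r}r\Big)\Big)\bigotimes_c\psi^r_{x_c}\qquad\text{on }\cC .
\]
By~\eqref{eq:approx}, $\varphi$ is within $r^{-1}(\log r)^C$ of $\gamma\,\Pi(\tau)\bigotimes_c\psi^r_{x_c}$ in the norm $\|\cdot\|_\cC$.

Each monomial of $\Pi$ has degree at most $d<k$, so there is a cell $c$ on whose coordinates it does not depend. The corresponding term is annihilated by $1-\proj{\psi^r_{x_c}}$. The squared norm in~\eqref{eq:prodQ} is therefore at most $r^{-2}(\log r)^C\leq1/r$, and Proposition~\ref{pro:joint} is proved. \qed

\subsection{Conclusion of the proof of Theorem~\ref{thm:main}}

Take $p$ large in terms of $A,p_1,p_2$. Since $q^r_{a,M}\leq1$, we may assume that $r$ is large and $r^p\eps\leq1$. Then $S\geq r^p$, so Corollary~\ref{cor:screen} applies at the radii $r^4$ and $4R$. Together with the energy condition in~\eqref{eq:hyp}, it gives
\begin{equation}\label{eq:beta}
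\frac1{S^2}\int_{D(0,S)}\beta(x)\,dx\leq C\big(r^{-1}+r^p\eps\big).
\end{equation}
For $x\in D(0,S)$ let $m=\lfloor r/2\rfloor$ and $\cN=\sum_{c=1}^mQ_{x+2rc}$. The projections in this sum commute, so $\binom\cN k$ is the sum of their products over all subsets of $k$ indices. By Proposition~\ref{pro:joint},
\[
\Tr\Gamma(\cN-k)_+^k\leq k!\,\Tr\Gamma\binom\cN k\leq m^k\beta(x).
\]
Jensen's inequality yields
\[
\frac1m\sum_{c=1}^mq^r_{a,M}(x+2rc)=\frac1m\Tr\Gamma\cN\leq\frac km+\beta(x)^{1/k}.
\]
We average over $x\in D(0,S)$. The shifts by $2rc$ change the average of $q^r_{a,M}$ by at most $Cr^2/S\leq Cr^2\eps$. By concavity and~\eqref{eq:beta}, we obtain~\eqref{eq:main} with $\theta=1/k$. \qed

\section{Applications to ground states}\label{sec:appl}

\subsection{Stability under perturbations}\label{sec:stab}

We first verify~\eqref{eq:basic}. With $t=(z_1+z_2)/\sqrt2$ and $v=(z_1-z_2)/\sqrt2$, write $\Phi=\sum_s\Phi_s(t,Z')\,v^s/\sqrt{s!}$, so that $\langle\pi^{(s)}_{12}\rangle=\|\Phi_s\|^2$. On the diagonal, $\partial_1-\bar z_1=(\partial_t-\bar t+\partial_v)/\sqrt2$. The operators $(\partial_t-\bar t)^j/\sqrt{j!}$ map the Bargmann space isometrically onto the mutually orthogonal Landau levels. Hence
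\[
\int_\C e=\binom N2\sum_{s<\ell}c_s\|\Phi_s\|^2,\qquad c_s=\sum_{m=s}^{\ell-1}2^{-m}\binom ms\in[2^{-\ell},2].
\]

Let $n_z$ be the occupation number of the coherent state at $z$, and let $\rho^{(2)}$ be the pair density. For fermions $\rho\leq1$ and $\rho^{(2)}\leq1$. For bosons $\rho(z)=\langle n_z\rangle$ and $\langle n_z(n_z-1)\rangle=\rho^{(2)}(z,z)\leq e(z)$. As in~\cite{ST}, the inequality $n\leq1+\binom n2$ gives the bound on $\rho$ in~\eqref{eq:basic}. Normal ordering of $n_zn_{z'}$ and the Cauchy--Schwarz inequality then give
\begin{equation}\label{eq:pair}
\rho^{(2)}(z,z')\leq2+e(z)+e(z').
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:stab}]
Laughlin's function has $\langle\sum|z_j|^2\rangle=N+\ell N(N-1)/2\leq\ell N^2/2$. Comparing energies, we find for $\Phi$
\[
\langle H_N\rangle\leq K\delta N,\qquad\int|z|^2\rho\leq\tfrac12\ell N^2+2\delta N^2 .
\]
By~\eqref{eq:basic}, the last two conditions in~\eqref{eq:hyp} hold with $\eps=K\delta$. We may thus use~\eqref{eq:incomp} with $L=\delta^{-1/(A+3)}$. It shows that $n(s)=N^{-1}\int_{|z|^2<s\ell N}\rho$ satisfies $n(s)\leq s+\delta^{c'}$ for $0\leq s\leq1$, with some $c'=c'(\ell)>0$. Put $b=1-n(1)$. Then
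\[
\frac1{\ell N^2}\int|z|^2\rho\geq\int_0^1(1-n(s))\,ds\geq\int_0^1\max\{1-s,b\}\,ds-\delta^{c'}=\frac{1+b^2}2-\delta^{c'} .
\]
Hence $b^2\leq2\delta+2\delta^{c'}$, which gives the first condition in~\eqref{eq:hyp}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:class}}

In a translation invariant ground state, $\rho$ is constant and $e=0$. The estimates~\eqref{eq:iota} and~\eqref{eq:void} hold for any state, and give $\ell\rho L^2\leq L^2+CL\log L+16\ell\rho L^{-2}$. Letting $L\to\infty$ proves $\rho\leq1/\ell$.

\subsubsection*{From ground states to Gibbs states}
Let $\rho=1/\ell$. Theorem~\ref{thm:main} applies for every $S$ with $\eps=1/S$, and $q^r_{a,M}$ depends neither on $x$ nor on $S$. Hence $q^r_{a,M}\leq Cr^{-\theta}$. Since $q^r_{a,M}$ is also at most the probability of finding $M$ particles in $D=D(0,a)$, dominated convergence gives
\[
q^r:=\sum_{M\geq1}q^r_{a,M}\longrightarrow0\qquad(r\to\infty).
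\]
For the state $\Gamma_\Omega$ in any disc $\Omega\supset D(0,r)$ we have
\begin{equation}\label{eq:trace}
\EE\,\big\|\proj{\varphi_D}-\proj{\psi^r_0}\big\|_1\leq2\sqrt{q^r}.
\end{equation}
This proves~\eqref{eq:inverse}. Its right side depends only on $\mu_\omega$, so the map $\omega\mapsto\mu_\omega$ is injective.

Let $\mu^r$ be obtained from $\mu_\omega$ by resampling the points in $D$ according to $|\psi^r_0|_*^2$. By~\eqref{eq:trace}, the two processes differ by at most $\sqrt{q^r}$ in total variation on every $\Omega$, hence on the plane. They give the same joint law to the points outside $D$ and the number inside. Their distance is therefore the expected distance between the two conditional laws in $D$. This proves the DLR equations.

\subsubsection*{From Gibbs states to ground states}
Let $\mu$ be a stationary Gibbs state and $D=D(x,a)$ with $a\geq1$. Along some sequence of $r$, the densities $|\psi^r_x|_*^2$ converge almost surely in $L^1$ to the conditional density in $D$. By Montel's theorem this density equals $|\psi_D|_*^2$ for a unit vector $\psi_D\in\B_M(D)$ divisible by $\Delta^\ell$. A holomorphic function on a connected domain is determined by its modulus up to a constant phase. So $\proj{\psi_D}$ is determined by the conditional law, and it is the limit of $\proj{\psi^r_x}$ along the sequence.

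Put $\Gamma_D=\EE_\mu\proj{\psi_D}$. Its particles are distributed as the points of $\mu$ in $D$, and $e=0$. Let $D'\subset D$ have radius at least $1$. The conditional wave functions of $\psi_D$ in $D'$ are holomorphic, and their squared moduli $|\cdot|_*^2$ are the conditional densities of $\mu$ in $D'$. They therefore equal $\psi_{D'}$ up to phases. Hence the states $\Gamma_D$ are compatible, and they extend to smaller discs by restriction. In the same way, $T_y\psi_D$ agrees up to a phase with the function $\psi_{D-y}$ of the shifted configuration, because $\mu$ is stationary. Thus $(\Gamma_D)$ is a translation invariant ground state with point process $\mu$. \qed

\subsection{Proof of Corollary~\ref{cor:bulk}}

Let $\bar\rho_N$ and $\bar e_N$ be the densities of $\overline\Gamma_N$. By~\eqref{eq:hyp} and~\eqref{eq:basic}, for each fixed disc $D$,
\[
\int_D\bar e_N\to0,\qquad\liminf_N\int_D\bar\rho_N\geq|D|/\ell .
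\]
By~\eqref{eq:basic} and~\eqref{eq:pair}, the number of particles in $D$ has a bounded second moment.

Let $D=D(0,t)$. The monomials $z^m$ form an orthogonal basis of both $\B_1(D)$ and $\B_1(D(0,2t))$. Let $\kappa_m\geq1$ be the ratio of their squared norms in the second space and in the first; then $\kappa_m\to\infty$. The second quantization $\mathcal K$ of the operator $z^m\mapsto\kappa_mz^m$ has compact resolvent on $\bigoplus_M\B_M(D)$, and
\[
\Tr\big[(\overline\Gamma_N)_D\,\mathcal K\big]=\int_{D(0,2t)}\bar\rho_N
\]
is bounded in $N$. So the states $(\overline\Gamma_N)_D$ are relatively compact in trace norm. Restriction is a contraction in this norm, and a diagonal argument produces an infinite-volume state $\omega$ as a subsequential limit.

The limit is translation invariant, since $\|T_x\overline\Gamma_NT_x^*-\overline\Gamma_N\|_1\leq C|x|/S_N$. For $D'\Subset D$, the energy $\int_{D'}e$ is given on each $\B_M(D)$ by a bounded nonnegative operator. Fatou's lemma in $M$ then shows that $\omega$ is a ground state. By uniform integrability, its filling factor is finite and at least $1/\ell$. Theorem~\ref{thm:class} now identifies $\omega$. Finally, Laughlin's function satisfies the hypothesis of the corollary, by Corollary~\ref{cor:stab} with $\lambda=0$ and $\kappa=N^{-1/2}$. This proves the last assertion. \qed

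\end{document}
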